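\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}

\title{On the Strong Novikov Conjecture for Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Baum--Connes assembly map is injective for every foliation whose holonomy groupoid is Hausdorff. This holds in every codimension, for reduced crossed products and with arbitrary coefficients. No assumption is made on the geometry of the leaves, and transversally we only need two derivatives.

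The proof has two independent parts. Using a nonlinear version of the Bott homomorphism of Higson, Kasparov and Trout, we show that assembly is injective for an \'etale groupoid whose fibres contain no expanders. We then show that a Hausdorff groupoid of germs of diffeomorphisms always has this property: a sequence of expanders would give rise to a local Lie group, and this is incompatible with the exactness of linear groups.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Co82} and \cite{BC}, Connes and Baum--Connes propose to compute the $K$-theory of the leaf space of a foliation by means of longitudinal index theory. In the formulation of Tu \cite{TuH}, the holonomy groupoid $G$ and a $G$-$C^*$-algebra $A$ determine an assembly map
\begin{equation}\label{eq:assembly}
 \mu_A\colon \Ktop_*(G;A)\longrightarrow K_*(A\rtimes_r G).
\end{equation}
Its injectivity is the strong Novikov conjecture for the foliation. It turns the vanishing of a longitudinal index, or its invariance under leafwise homotopy equivalences \cite{HS}, into a topological statement.

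Higson, Lafforgue and Skandalis \cite{HLS} show that injectivity fails for certain non-Hausdorff holonomy groupoids. They also show that it fails for certain Hausdorff groupoids which do not come from foliations. This leaves the case of a foliation with Hausdorff holonomy groupoid, which our main result settles.

\begin{theorem}\label{thm:intro}
Let $G$ be the holonomy groupoid of a foliation of class $C^2$. If $G$ is Hausdorff, then \eqref{eq:assembly} is injective for every separable $G$-$C^*$-algebra $A$.
\end{theorem}

The hypothesis is automatic for foliations which are transversally real analytic, transversally holomorphic or Riemannian.

Earlier results restrict either the foliation or the classes to be detected. Connes \cite{Co86} treats arbitrary foliations and detects the classes seen by the transverse fundamental class and by Gelfand--Fuchs cohomology. Tu proves injectivity for hyperbolic foliations \cite{TuH} and bijectivity for amenable and a-T-menable ones \cite{TuA}. B\"onicke and Proietti \cite{BP}, extending a method of Higson \cite{Hi}, prove injectivity for \'etale groupoids which are strongly amenable at infinity. For the related problem on groups of diffeomorphisms, the results of Gong, Wu and Yu \cite{GWY} and of Deng and Tian \cite{DT} require the derivatives to tend to infinity in a suitable averaged sense. Some use of the differentiable structure is unavoidable, since injectivity has recently been disproved even for torsion-free groups without coefficients \cite{OA}.

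Our approach does not require a coarse embedding of the leaves into Hilbert space. In the absence of expanders, each probability measure on a fibre of $G$ is either concentrated on a bounded set or spread out by some slowly varying map to a Hilbert sphere. The map depends on the measure. We therefore make the measure a variable of the Bott element, and impose the fixed point condition that it be supported where its own map is nearly constant. Only measures with bounded support satisfy this condition. This localises the Bott element, while a homotopy of Leray--Schauder type shows that no topological information is lost. The use of families of Lipschitz maps goes back to Connes, Gromov and Moscovici \cite{CGM}, and the operator algebraic framework is that of \cite{HKT,HK,TuA}.

To exclude expanders, we show that most germs in an expander extend to a ball of fixed size. A sequence of expanders then converges to a measure on a compact set of embeddings. An argument in the spirit of Weil's converse to Haar's theorem produces a locally compact local group from this measure. By Goldbring's solution of the local version of Hilbert's fifth problem \cite{Go} it is locally linear, and the theorem of Guentner, Higson and Weinberger \cite{GHW} gives a contradiction.

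\begin{remark}
The foliated manifold need not be compact. We make no claim about surjectivity of \eqref{eq:assembly}, nor about the existence of a splitting.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the facts on assembly maps and expanders which we use. In Section \ref{sec:bott} we construct the nonlinear Bott homomorphism and prove injectivity for groupoids without expanders. Section \ref{sec:germs} analyses expanders in groupoids of germs. The proof of Theorem \ref{thm:intro} is completed in Section \ref{sec:proof}.

\section{\'Etale Groupoids and Expanders}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:germs}, $G$ is a second countable, locally compact, Hausdorff \'etale groupoid with unit space $T$ and range map $r$. It acts by left multiplication on the discrete fibres $G^x=r^{-1}(x)$. The image of a continuous section of $r$ over an open set $U$ is open and closed in $r^{-1}(U)$. Coefficient algebras are separable, crossed products are reduced, and $\otimes_T$ is the maximal tensor product over $C_0(T)$.

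\subsection{The Assembly Map}
The group $\Ktop_*(G;A)$ is the direct limit of the groups $KK^G_*(C_0(Y),A)$ of Le Gall \cite{LG}, where $Y$ runs through the cocompact subspaces of the universal proper $G$-space. The map $\mu_A$ is descent followed by the product with a canonical class $[p_Y]\in K_0(C_0(Y)\rtimes G)$. These constructions are invariant under Morita equivalence of groupoids \cite{LG,TuH}. We use the following results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item Every morphism of $KK^G$ is a composition of classes of equivariant $*$-homomorphisms and of inverses of such classes.
\item If $A$ is proper, i.e.\ an equivariant $C_0(W)$-algebra for a proper $G$-space $W$, then $\mu_A$ is an isomorphism.
\item Suppose that a morphism of $KK^G$ becomes invertible on every open subgroupoid of the form $\Gamma\ltimes U$, with $\Gamma$ a finite group and $U\subset T$ open. Then it induces an isomorphism on $\Ktop_*(G;\cdot)$.
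\end{enumerate}
\end{theorem}
\begin{proof}
For (1) see Oyono-Oyono's appendix to \cite{La}. For (2) and (3) see \cite[Theorems B, C and 4.4]{BP}.
\end{proof}

\subsection{Weighted Expanders}

\begin{definition}
Let $(X,m)$ be a standard probability space and $\varpi$ a symmetric measure on $X\times X$ whose marginal is at most $m$. Put $\partial A=\varpi(A\times A^c)$. We call $X$ an \emph{$h$-expander} if
\[
 \partial A\ge h\,m(A)\,m(A^c)\qquad\text{for all Borel sets }A\subset X.
\]
A subset $Y$ is equipped with the restrictions of $m$ and $\varpi$, both divided by $m(Y)$. If $X$ is finite, we discard points of mass zero, and call a pair of distinct points of positive $\varpi$-measure an \emph{edge}.
\end{definition}

\begin{lemma}\label{lem:poincare}
Let $X$ be an $h$-expander.
\begin{enumerate}
\item If $f$ is a measurable map to $\ell^1$ or to a separable Hilbert space, then
\[
 h\iint\|f(v)-f(w)\|\,dm(v)\,dm(w)\le\int\|f(v)-f(w)\|\,d\varpi(v,w).
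\]
\item If $X$ is finite and a real function $f$ varies by at most $1$ along edges, then $\iint|f(v)-f(w)|^p\,dm\,dm$ is bounded in terms of $h$ and $p$.
\item If $X$ is finite and $m(v)\ge c$, then a ball about $v$, of radius depending only on $h$ and $c$, has mass at least $0.9$.
\end{enumerate}
\end{lemma}
\begin{proof}
For characteristic functions, (1) is the definition. Integration over level sets gives it for real functions. Summing over coordinates, or averaging over Gaussian linear functionals, gives the general case. The points outside $A$ which are adjacent to $A$ have mass at least $\partial A$. This gives (3). It also shows that the mass of the set on which $f$ differs from its median by more than $n$ decays exponentially in $n$, which gives (2).
\end{proof}

The next lemma is a version of expander pruning; compare \cite{SW}.

\begin{lemma}\label{lem:prune}
Let $X$ be an $h$-expander.
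\begin{enumerate}
\item If $m(D)\le\frac23$ and $\partial D\le \frac h{100}+\frac h4m(D)$, then $m(D)\le0.12$.
\item If $m(E)\le\min\{\frac h{100},\frac23\}$, then $X\setminus E$ contains an $\frac h4$-expander of mass at least $0.88$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from $\partial D\ge\frac h3m(D)$. The two conditions in (1) hold for $E$ and pass to increasing unions. Choose $D\supset E$ maximal with these conditions, up to null sets. If $D^c=A\sqcup B$ with $0<m(A)\le m(B)$, then $m(D\cup A)\le\frac23$ and $\partial(D\cup A)\le\partial D+\varpi(A\times B)$. Maximality gives $\varpi(A\times B)>\frac h4m(A)$. Hence $D^c$ is an $\frac h4$-expander.
\end{proof}

\begin{definition}\label{def:free}
For $K\subset G$, we call $a,b\in G^x$ \emph{$K$-close} if $a^{-1}b\in K\cup T$. The groupoid $G$ is \emph{expander free} if for every compact $K$ and every $h>0$ there is $c>0$ with the following property: each finite $h$-expander which lies in a fibre $G^x$, and whose edges join $K$-close points, has a point of mass at least $c$.
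\end{definition}

\section{A Nonlinear Bott Homomorphism}\label{sec:bott}

Throughout this section $G$ is expander free. We put $\cS=C_0(-1,1)$ and $M=2000$.

\subsection{The Algebra of a Hilbert Bundle}
Let $H_0$ be a separable real Hilbert space. We regard $(v,s)\in H_0\times[0,\infty)$ as a self-adjoint element, with square $\|v\|^2+s^2$, of the complex Clifford $C^*$-algebra of $H_0\oplus\R$. The functions
\[
 \beta_w(f)\colon (v,s)\mapsto f(v-w,s),\qquad w\in H_0,\ f\in C_0(\R),
\]
generate the algebra $\cA(H_0)$ of Higson, Kasparov and Trout \cite{HKT}; for this description compare \cite{GWY}. We forget its grading. Let $Z(H_0)$ be $H_0\times[0,\infty)$ with the weakest topology in which all functions $\|v-w\|^2+s^2$ are continuous. These functions are proper, and $\cA(H_0)$ is a $C_0(Z(H_0))$-algebra. If a finite group $\Gamma$ acts orthogonally on $H_0$, then
\[
 \beta_0\colon\cS\to\cA(H_0)
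\]
is a $KK^\Gamma$-equivalence. This is the periodicity theorem of \cite{HKT,HK}, combined with the homotopy equivalence $\cS\subset C_0(\R)$.

We apply this to the fibres of the continuous field
\[
 H_x=\ell^2(G^x)\oplus H'_x,\qquad H'_x=\ell^2(G^x\times\N)\otimes\ell^2,
\]
on which $G$ acts linearly. Let $\Gamma\ltimes U$ be an open subgroupoid with $\Gamma$ finite. Then $H|_U$ has the constant field with fibre $H_0=\ell^2(\Gamma)\otimes\ell^2$ as an invariant orthogonal summand. By Kasparov's stabilisation theorem it is equivariantly isomorphic to this field. In particular $H$ is non-equivariantly trivial. The spaces $Z(H_x)$ therefore form a locally compact $G$-space $Z$, and the algebras $\cA(H_x)$ form an equivariant $C_0(Z)$-algebra $\cA$. By Theorem \ref{thm:known}(3), for every $A$ we get an isomorphism
\begin{equation}\label{eq:bott}
 (\beta_0)_*\colon\Ktop_*(G;\cS\otimes A)\xrightarrow{\ \cong\ }\Ktop_*(G;A\otimes_T\cA).
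\end{equation}

Write a point of $Z$ over $x$ as $z=(v,s)$, with $v=(\xi,\eta)\in\ell^2(G^x)\oplus H'_x$. Put
\[
 W=\{z\in Z:\ s<M+2\text{ and }\xi(a)>M+2\text{ for some }a\}.
\]
For $z\in W$ let $\lambda_z$ be the finitely supported probability measure on $G^x$ proportional to $(\xi-M-2)_+$.

\begin{lemma}
The set $W$ is open and invariant, and $G$ acts properly on it. The function $(z,a)\mapsto\lambda_z(a)$ is continuous, and locally in $z$ the supports lie in a compact subset of $G$.
\end{lemma}
\begin{proof}
Given a point of $W$, choose a section $w$ of $H$ whose first component lies in $C_c(G)$ and for which $\|v-w\|^2+s^2<(M+2)^2$ at this point. This inequality defines an open set. On it $s<M+2$, and $\xi<M+2$ outside the support of that component. As $\xi(a)$ is continuous in $(z,a)$, all assertions except properness follow. If $z$ and $gz$ lie in a compact subset of $W$, then $\lambda_z$ and $g\lambda_z$ are supported in a fixed compact set $E$. Hence $g\in EE^{-1}$.
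\end{proof}

Thus the ideal $\cD=C_0(W)\cA$ is a proper $G$-algebra.

\subsection{Maps Which Spread Out a Measure}
Fix a compact symmetric set $K\subset G$ and $0<\eps\le1/M$. A map $F$ from $G^x$ to the unit sphere of a Hilbert space is called \emph{slow} if $\|F(a)-F(b)\|\le\eps$ for all $K$-close $a,b$. The duality argument in the next lemma is of the kind used in \cite{Os,Te}.

\begin{lemma}\label{lem:spread}
There is an open set $L\supset K\cup T$, with $L\setminus T$ relatively compact, for which the following holds. For every finitely supported probability measure $\lambda$ on a fibre $G^x$ there is a slow map $F\colon G^x\to\ell^2$ such that
\begin{equation}\label{eq:spread}
 \text{for each }a\in G^x:\qquad \Big\langle F(a),\int F\,d\lambda\Big\rangle<0.99\quad\text{or}\quad\lambda(aL)>\tfrac12 .
\end{equation}
Moreover, outside a finite set $F$ equals a unit vector $F_\infty$ with $\langle F_\infty,\int F\,d\lambda\rangle<0.99$.
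\end{lemma}
\begin{proof}
Let $d$ be the path metric, possibly infinite, of the locally finite graph on $G^x$ which joins $K$-close points. Fix an integer $N\ge\pi/\eps$ and put $\delta=\eps^2/4$. For $E\subset G^x$ put $\theta_E(a)=\frac\pi2\min\{1,d(a,E)/N\}$. Let $X_0$ be the $N$-neighbourhood of $\supp\lambda$. We apply the minimax theorem to the function
\[
 \lambda(A)\lambda(A^c)-\delta^{-1}|1_A(a)-1_A(b)|
\]
of a subset $A\subset X_0$ and a $K$-close pair $a,b\in X_0$. There are two cases.

In the first case there is a random subset $A$ for which the expectation is at least $\frac1{100}$ for every pair. Then $\mathbb E\,\lambda(A)\lambda(A^c)\ge\frac1{100}$, and each pair is separated with probability at most $\delta/4$. The random variables $u(a)=2\cdot1_A(a)-1$ are unit vectors in $L^2$. They satisfy $\|u(a)-u(b)\|\le\eps/2$ for $K$-close points, and $\|\int u\,d\lambda\|^2\le0.96$. With $E=\supp\lambda$, put $F=(u\cos\theta_E,\sin\theta_E)$ on $X_0$ and $F=F_\infty=(0,1)$ elsewhere. This map is slow and $\|\int F\,d\lambda\|<0.99$.

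In the second case there is a symmetric probability measure $\nu$ on $K$-close pairs in $X_0$ such that, with $\varpi=\nu/2$,
\[
 \lambda(A)\lambda(A^c)<\tfrac1{100}+4\delta^{-1}\partial A\qquad\text{for all }A\subset X_0 .
\]
Let $m$ be the average of $\lambda$ and the marginal of $\nu$, and put $h=\delta/400$. Choose $D\subset X_0$ maximal with $\lambda(D)\le0.6$ and $\partial D\le h\,m(D)$. Then $\lambda(D)\lambda(D^c)<\frac1{50}$, so $\lambda(D)<0.03$. If $X_0\setminus D=A\sqcup B$ with $A\ne\emptyset$ and $\lambda(A)\le\lambda(B)$, maximality gives $\varpi(A\times B)>h\,m(A)$. Hence $X_0\setminus D$ is an $h$-expander. By Definition \ref{def:free} and Lemma \ref{lem:poincare}(3), a ball $E\subset G^x$ of radius $R=R(K,\eps)$ contains nine tenths of its mass. Since $\lambda\le2m$, we get $\lambda(E)\ge0.77$. Put $F=(\cos\theta_E,\sin\theta_E)$ and $F_\infty=(0,1)$. Then $\langle F_\infty,\int F\,d\lambda\rangle\le0.23$. If $F(a)\ne F_\infty$, then $E\subset aL$, provided that we choose $L\supset(K\cup T)^{N+2R}$.
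\end{proof}

\begin{proposition}\label{prop:family}
There are slow maps $F_z\colon G^x\to H'_x$, for $z\in W$ over $x$, such that $F_z(a)$ is norm continuous in $(z,a)$, $F_{gz}(ga)=gF_z(a)$, and the pair $(F_z,\lambda_z)$ satisfies \eqref{eq:spread}.
\end{proposition}
\begin{proof}
Given $z_0\in W$ over $x_0$, take $F$ as in Lemma \ref{lem:spread} for $\lambda_{z_0}$. Choose a finite set containing $\supp\lambda_{z_0}$ outside which $F=F_\infty$. Choose disjoint sections of $r$ through its points, over a neighbourhood $U$ of $x_0$. Extend $F$ to be constant on these sections and equal to $F_\infty$ on the rest of $r^{-1}(U)$. This extension is locally constant.

After shrinking $U$ it is slow on every fibre. Otherwise there would be $K$-close pairs violating the bound, over points tending to $x_0$. One member of each pair lies on one of the sections. As $K$ is compact, a subsequence converges to a $K$-close pair in $G^{x_0}$ violating the bound, which is impossible. Condition \eqref{eq:spread} follows from finitely many strict inequalities. As $L$ is open, they persist for $\lambda_z$ with $z$ in a neighbourhood of $z_0$.

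Since $W$ is proper, there are functions $\rho_j\in C_c(W)$, each supported in such a neighbourhood with associated map $F_j$, for which $\sum_j\sum_{g\in G^x}\rho_j(g^{-1}z)^2=1$ is a locally finite sum. Put
\[
 F_z(a)=\sum_{j}\sum_{g\in G^x}\rho_j(g^{-1}z)\,\delta_{(g,j)}\otimes F_j(g^{-1}a).
\]
The inner products $\langle F_z(a),F_z(b)\rangle$ are convex combinations of those of the translated maps $F_j$. Hence $F_z$ is slow and satisfies \eqref{eq:spread}.
\end{proof}

\subsection{Construction of the Homomorphism}
Let $Y$ be a $G$-space with an equivariant family of probability measures $\omega_y$ on the fibres of $G$. We assume that $\omega_y(a)$ is continuous, that locally in $y$ the supports lie in a compact set, and that any two points of $\supp\omega_y$ are $K$-close.

Choose a continuous $k\colon G\to[0,1]$ which is $1$ on $L$ and has compact support outside $T$. For a finitely supported probability measure $\lambda$ on $G^x$, and for $z\in W$ over $x$, define functions on $G^x$ by
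\begin{align*}
 \chi_\lambda(b)&=\min\Big\{1,\ 2\sum_{b'}k(b^{-1}b')\lambda(b')\Big\},\\
 \alpha_z(b)&=\min\big\{1,\ (\langle\eta,F_z(b)\rangle-M+3)_+\big\}.
\end{align*}
For $y\in Y$ and $z\in W$ over the same point put
\[
 \Theta(y,z)=\Big((M+4)\,\chi_{\lambda_z}\alpha_z,\ M\int F_z\,d\omega_y\Big)\in H_x .
\]
This map is equivariant and norm continuous. For $f\in\cS$ define
\[
 b^Y(f)(y,z)=f\big(v-\Theta(y,z),s\big).
\]

\begin{proposition}\label{prop:bott}
This formula defines an equivariant $C_0(Y)$-linear $*$-homomorphism
\[
 b^Y\colon\cS\otimes C_0(Y)\to C_0(Y)\otimes_T\cD .
\]
Its composition with the inclusion of $\cD$ in $\cA$ is equivariantly homotopic to the map induced by $\beta_0$.
\end{proposition}
\begin{proof}
We treat $\Theta$ and the homotopy together. Write $P=M\int F_z\,d\omega_y$. Let $\Theta_t$, $0\le t\le3$, be the path which is linear on each unit interval and has the values
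\begin{align*}
 \Theta_0&=\Theta, & \Theta_1&=\big((M+4)\chi_{\omega_y}\alpha_z,\,P\big),\\
 \Theta_2&=\big((M+4)\chi_{\omega_y},\,P\big), & \Theta_3&=\big((M+4)\chi_{\omega_y},\,0\big).
\end{align*}
Denote the first component of $\Theta_t$ by $\Psi_t$. We claim that the closed set
\[
 \Sigma=\{(t,y,z):\ z\in W,\ \|v-\Theta_t(y,z)\|^2+s^2\le1\}
\]
is compact over each compact subset of $Y$.

Let $(t,y,z)\in\Sigma$ and $a\in\supp\omega_y$. Then $\chi_{\omega_y}(a)=1$. Suppose first that $t\le2$. As $M\eps\le1$, we have $\|\eta-MF_z(a)\|\le2$, so that $\alpha_z(a)=1$.

Suppose in addition that $t\le1$, and let $b\in\supp\lambda_z$. Then $\xi(b)>M+2$ and $\|\xi-\Psi_t\|\le1$ imply $\alpha_z(b)>0$. It follows that $\langle F_z(a),F_z(b)\rangle>1-5/M$, that is, $\|F_z(a)-F_z(b)\|^2<10/M$. Consequently
\[
 \langle F_z(b),F_z(b')\rangle>1-20/M=0.99\qquad\text{for all }b,b'\in\supp\lambda_z\cup\{a\}.
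\]
By \eqref{eq:spread}, all these points $b$ satisfy $\lambda_z(bL)>\frac12$. Therefore $\chi_{\lambda_z}(a)=1$ and $\supp\lambda_z\subset aLL^{-1}$.

We conclude that for every $t\in[0,3]$ we have $\Psi_t(a)=M+4$. Moreover, if $y$ ranges over a compact set, then $\Psi_t$ is supported in a fixed compact set $E\subset G$. Thus $w=(\Psi_t,0)$ ranges in a norm compact subset of $H$, and
\[
 \|v-w\|^2+s^2\le(M+1)^2,\qquad \xi(a)\ge M+3\ \text{ for some }a\in E .
\]
These conditions define a compact subset of $Z$ which is contained in $W$. This proves the claim.

For $f\in\cS$ and $c\in C_c(Y)$, the function $c(y)f(v-\Theta_t(y,z),s)$ therefore has compact support over $W$. Locally $\Theta_t$ is uniformly approximated by continuous sections of $H$ over $T$. A partition of unity shows that the function belongs to $C([0,3])\otimes C_0(Y)\otimes_T\cD$. We obtain a homotopy of equivariant $*$-homomorphisms which starts at $b^Y$. The vector $\Theta_3$ depends only on $y$, and every $z\in Z$ with $\|v-\Theta_3\|^2+s^2\le1$ lies in $W$. So in $\cA$ the homotopy ends at $\beta_{\Theta_3(y)}$. Finally we contract $\Theta_3(y)$ linearly to $0$.
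\end{proof}

\subsection{Application to the Assembly Map}

\begin{theorem}\label{thm:free}
If $G$ is expander free, then $\mu_A$ is injective for every $A$.
\end{theorem}
\begin{proof}
Carry out the above construction for symmetric compact sets $K_n$ whose interiors increase to $G$, and for numbers $\eps_n\to0$. The algebra $\cD$ does not depend on $n$. Take $Y=G$ and $\omega_a=\delta_a$, and restrict the resulting homomorphisms to $T\subset G$. This gives $C_0(T)$-linear $*$-homomorphisms $b_n\colon\cS\otimes C_0(T)\to\cD$. For $g\in K_n$, the vectors $\Theta(g,z)$ and $\Theta(r(g),z)$ differ by at most $M\eps_n$. Hence, for each $f\in\cS$, the multipliers $b_n(f)$ are asymptotically invariant, uniformly on compact subsets of $G$.

Put $B_A=(A\otimes_T\cD)\rtimes_rG$. Both $b_n(f)$ and the elements $e\in A\rtimes_rG$ are multipliers of $B_A$. Their products lie in $B_A$ and their commutators tend to $0$, as one checks for compactly supported $e$. Since $\cS$ is nuclear, $f\otimes e\mapsto(b_n(f)e)_n$ defines a $*$-homomorphism
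\[
 \cS\otimes(A\rtimes_rG)\to\ell^\infty(\N,B_A)/c_0(\N,B_A).
\]
No exactness of $G$ is needed here. Lifting projections and unitaries, we obtain
\[
 b_A\colon K_*\big(\cS\otimes(A\rtimes_rG)\big)\to\prod_nK_*(B_A)\Big/\bigoplus_nK_*(B_A).
\]
Both sides are functors on $KK^G$, and $b_A$ is natural for equivariant $*$-homomorphisms. By Theorem \ref{thm:known}(1) it is natural on $KK^G$.

After suspending $A$ it suffices to treat degree zero. Let $Y$ be proper and cocompact, and let $x\in KK^G(C_0(Y),A)$ satisfy $\mu_A(x)=0$. Choose a nonnegative $c\in C_c(Y)$ with $\sum_gc(g^{-1}y)=1$, and put $\omega_y(g)=c(g^{-1}y)$. For large $n$, Proposition \ref{prop:bott} gives homomorphisms $b^Y_n$, and hence classes
\[
 x_n=[b_n^Y]\otimes(x\otimes_T1_{\cD})\in KK^G\big(\cS\otimes C_0(Y),A\otimes_T\cD\big).
\]
For $y$ in a compact set and $n$ large, $\supp\omega_y\subset K_n$. Thus $b_n^Y(f)-b_n(f)\to0$ uniformly on compact subsets of $Y$. This means that $b_{C_0(Y)}$ is induced by the sequence of $*$-homomorphisms $b_n^Y\rtimes_rG$. We evaluate on the suspension of $[p_Y]$ and use naturality with respect to $x$. This shows that the sequence $\mu_{A\otimes_T\cD}(x_n)$ represents $b_A(\mu_A(x))=0$.

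By Theorem \ref{thm:known}(2), $x_n$ vanishes in $\Ktop_1(G;A\otimes_T\cD)$ for large $n$. By Proposition \ref{prop:bott}, its image in $\Ktop_1(G;A\otimes_T\cA)$ is the image of $x$ under suspension and the isomorphism \eqref{eq:bott}. Hence $x$ vanishes in $\Ktop_0(G;A)$.
\end{proof}

\section{Expanders in Groupoids of Germs}\label{sec:germs}

Now let $T$ be open in $\R^q$, $q\ge1$, and let $G$ be the groupoid of germs of a pseudogroup of $C^2$ diffeomorphisms. The Hausdorff property is used in the following form.
\begin{itemize}
\item[(H)] Two elements of the pseudogroup which are defined on a connected open set, and have the same germ at one of its points, agree on this set.
\end{itemize}

\emph{In this section we assume that $G$ is not expander free.} Thus there are a compact $K\subset G$, a number $0<h\le1$ and finite $h$-expanders $X_n\subset G^{x_n}$ whose edges join $K$-close points and whose largest point masses tend to $0$. These properties survive, with a smaller $h$, when we pass to subexpanders of mass at least $0.88$. We do so without changing notation.

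For $v\in X_n$ let $p_v$ be the source of $v$. Then $w^{-1}v$ is a germ from $p_v$ to $p_w$. By compactness of $K$ there are $\delta>0$ and a finite symmetric set $S$ of elements $s\colon U_s\to T$ of the pseudogroup, with bounded first and second derivatives, as follows. Every edge $(v,w)$ has a label $s_{wv}\in S$ which is defined on $B(p_v,\delta)$ and has germ $w^{-1}v$ at $p_v$, and $s_{vw}=s_{wv}^{-1}$. We write $B_t$ for the open ball of radius $t$ about $0$ in $\R^q$, and $B=B_1$.

\subsection{Extension of the Germs to a Ball}
The germs $w^{-1}v$ are long words in $S$, and a priori they are defined only on very small sets.

\begin{proposition}\label{prop:extend}
After passing to subexpanders, there are $\Lambda\ge1$, a compact set $\cY\subset C^1(\overline B,\R^q)$ of $\Lambda$-bi-Lipschitz maps, and elements $\phi_v\in\cY$ for all $n$ and $v\in X_n$, with the following properties:
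\begin{enumerate}
\item $\phi_v(\overline B)\subset B(p_v,\delta/2)$, and $\phi_w=s_{wv}\phi_v$ for every edge $(v,w)$;
\item distinct points of $X_n$ give maps with distinct germs at $0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $X=X_n$. All constants are independent of $n$, and we may assume that all point masses are small.

\emph{Step 1: the first derivative.} Let $A_v$ be the derivative of the germ $v^{-1}$. For edges, $A_wA_v^{-1}$ lies in a fixed compact subset of $GL_q(\R)$. The group of upper triangular matrices with positive diagonal is amenable, so it has a proper affine isometric action on a Hilbert space \cite{BCV}. Write $A_v=k_vb_v$ with $k_v$ orthogonal and $b_v$ in this group. Apply Lemma \ref{lem:poincare}(1) to $v\mapsto b_v^{-1}\cdot0$. We find $v_0$ such that $A_vA_{v_0}^{-1}$ lies in a fixed compact set for all $v$ outside a set of mass $h/100$. We prune by Lemma \ref{lem:prune} and replace $A_v$ by $A_vA_{v_0}^{-1}$. Then the $A_v^{\pm1}$ are uniformly bounded.

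For a small $\rho>0$ put $\iota_v(y)=p_v+\rho A_vy$. For an edge $(v,w)$, the map $\sigma_{wv}=\iota_w^{-1}s_{wv}\iota_v$ is defined on $B_3$, and we restrict it to this ball. It satisfies
\[
 \sigma_{wv}(0)=0,\qquad D\sigma_{wv}(0)=I,\qquad|D^2\sigma_{wv}|=O(\rho).
\]

\emph{Step 2: choice of a subexpander.} Put $p=2q$. A \emph{cell} is a set $g(B_t)$, where $0<t\le1$ and $g$ is a $C^1$ map with $g(0)=0$ and $|Dg-I|\le\frac1{10}$. A \emph{system} on a subset $Y\subset X$ consists of sets $U_v$, each a possibly empty union of cells, and $C^2$ diffeomorphisms $\tau_{wv}\colon U_v\to U_w$, for $v,w\in Y$, such that
\[
 \tau_{uw}\tau_{wv}=\tau_{uv},\qquad|D\tau_{wv}-I|\le\tfrac1{10},\qquad\tau_{wv}=\sigma_{wv}|_{U_v}\ \text{ for edges}.
\]
Put $e_v=\sum_{w\in Y}m(w)\int_{U_v}|D^2\tau_{wv}|^p$, and let $\gamma>0$ be a small constant. We call the system \emph{admissible} if $m(Y^c)\le\frac23$ and
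\begin{equation}\label{eq:admissible}
 \partial Y+\frac1\gamma\sum_{v\in Y}m(v)e_v\ \le\ \frac h4\,m(Y^c)+\frac h{100}\min_{v\in Y}\frac{\vol U_v}{\vol B_2}.
\end{equation}
The empty system on $X$ is admissible. Fix a minimal subset $Y$ which carries an admissible system. By Lemma \ref{lem:prune}(1), $m(Y)\ge0.88$.

Minimality has two consequences. First, $Y$ is an $\frac h4$-expander, and in particular connected. Indeed, a nonempty set $A\subset Y$ with $m(A)\le m(Y)/2$ and $\varpi(A\times(Y\setminus A))\le\frac h4m(A)$ could be removed without violating admissibility. Second, \emph{every} admissible system on $Y$ has $e_v<\gamma$ for all $v$. Indeed, removing $v$ increases $\partial Y$ by at most $m(v)$, decreases the second term by at least $m(v)e_v/\gamma$, and does not decrease the right hand side.

Consider an admissible system on $Y$, and let $u,v\in Y$. Since $e_u+e_v<2\gamma$, there is $w\in Y$ with
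\[
 \int_{U_u}|D^2\tau_{wu}|^p+\int_{U_v}|D^2\tau_{wv}|^p\le3\gamma .
\]
The chain rule for $\tau_{uv}=\tau_{wu}^{-1}\tau_{wv}$ gives
\begin{equation}\label{eq:sobolev}
 \|D^2\tau_{uv}\|_{L^p(U_v)}=O(\gamma^{1/p}).
\end{equation}
If the system is nonempty, then $D\tau_{uv}(0)=I$, because $Y$ is connected. We apply Morrey's inequality to $(D\tau_{uv})\circ g$ on $B_t$ for each cell $g(B_t)\subset U_v$. Choosing $\gamma$ small in terms of $q$, we get the improved bound
\begin{equation}\label{eq:improved}
 |D\tau_{uv}-I|\le\tfrac1{20}.
\end{equation}

\emph{Step 3: enlarging the system.} Fix $o\in Y$, a spanning tree of $Y$, and an admissible system $(U^0_v)$ on $Y$. Let $\tau_v$ be the composition of the maps $\sigma$ along the tree from $o$ to $v$, on its natural domain. It is injective. Any system on $Y$ satisfies $U_v=\tau_v(U_o)$ and $\tau_{wv}=\tau_w\tau_v^{-1}$. Consider the numbers $t\in[0,1]$ for which there is an admissible system with $U_o=U_o^0\cup B_t$. By monotone convergence there is a largest one. We claim that it is $1$ if $\rho$ is small.

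Suppose that $t<1$, and read $\overline{B_0}$ as $\{0\}$. Cells lie in $B_{1.1}$ and the maps $\sigma$ are defined on $B_3$. By induction along the tree, every $\tau_v$ is defined near $\overline{B_t}$. By \eqref{eq:improved} there is $t'\in(t,1]$ such that on $B_{t'}$ all $\tau_v$ are defined, take values in $B_2$, and satisfy $|D\tau_w(D\tau_v)^{-1}-I|\le\frac1{10}$. For any edge $(v,w)$ of $Y$, the maps $\tau_w$ and $\sigma_{wv}\tau_v$ are defined on $B_{t'}$. Both have the germ $\iota_w^{-1}(w^{-1}o)\iota_o$ at $0$, so they agree by (H). Hence $U_o^0\cup B_{t'}$ defines a system.

It remains to check \eqref{eq:admissible}. On $B_{t'}$ put $Q_v=(D\tau_v)^{-1}D^2\tau_v$. Then
\[
 Q_w-Q_v=(D\tau_w)^{-1}\,(D^2\tau_{wv}\circ\tau_v)(D\tau_v,D\tau_v).
\]
For edges this is $O(\rho)$. Lemma \ref{lem:poincare}(2), applied on $Y$, gives the pointwise estimate
\[
 \sum_{v,w\in Y}m(v)m(w)\,|D^2\tau_{wv}\circ\tau_v|^p=O(\rho^p).
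\]
Let $V$ be the volume added to $U_o$. The left hand side of \eqref{eq:admissible} increases by $O(\rho^pV/\gamma)$. Each $\vol U_v$ increases by at least $(9/10)^qV$. So for $\rho$ small, independently of $n$ and $t$, the new system is admissible. This contradiction proves the claim.

Replace $X$ by $Y$ and put $\phi_v=\iota_v\tau_v|_{\overline B}$. These maps are uniformly bi-Lipschitz. By \eqref{eq:sobolev} they are bounded in $W^{2,p}(B)$, and hence relatively compact in $C^1(\overline B)$. Property (1) holds for small $\rho$. Property (2) holds because $\phi_w\phi_v^{-1}$ has germ $w^{-1}v$ at $p_v=\phi_v(0)$.
\end{proof}

\subsection{The Limit Measure}
For $s\in S$ let $\cY_s$ be the compact set of those $\phi\in\cY$ for which $\phi(\overline B)$ has distance at least $\delta/2$ from $\R^q\setminus U_s$ and $s\phi\in\cY$. Push $m$ forward to $\cY$ by $v\mapsto\phi_v$. Push the restriction of $\varpi$ to the edges labelled $s$ forward by $(v,w)\mapsto\phi_v$. Along a subsequence these measures converge weakly to a probability measure $\nu$ on $\cY$ and to measures $\nu_s$ on $\cY_s$, with
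\begin{equation}\label{eq:limit}
 \sum_s\nu_s\le\nu,\qquad s_*\nu_s=\nu_{s^{-1}} .
\end{equation}
Lemma \ref{lem:poincare}(1) passes to the limit for continuous real functions, and then by approximation in $L^1(\nu)$ for characteristic functions. So $(\cY,\nu)$, with edge measure $\sum_s(\mathrm{id},s)_*\nu_s$, is an $h$-expander.

Write $\nu_s=f_s\nu$, and let $\|\cdot\|$ denote the total variation norm on measures. If $\lambda$ is a probability measure and $\lambda^s$ is the normalisation of $f_s\lambda$, then for any $\phi$
\begin{equation}\label{eq:reweight}
 f_s(\phi)\,\|\lambda-\lambda^s\|\le2\int|f_s-f_s(\phi)|\,d\lambda .
\end{equation}
If $f_s\lambda=0$, this holds for an arbitrary probability measure $\lambda^s$.

Fix a dense sequence $y_1,y_2,\dots$ in $B$ and put $\pi_k(\phi)=(\phi(y_1),\dots,\phi(y_k))$.

\begin{proposition}\label{prop:finite}
For some $k$, the map $\pi_k$ is injective on a compact set $\cY'\subset\cY$ with $\nu(\cY')\ge1-h/100$.
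\end{proposition}
\begin{proof}
For $\phi\ne\psi$ let $e(\phi,\psi)\in L^2(B,\R^q)$ be the unit vector in the direction of the function $(D\phi)^{-1}(\psi-\phi)$. Put $e(\phi,\phi)=0$. By compactness of $\cY$, the $C^1$-diameters of the fibres of $\pi_k$ tend to $0$ uniformly. For $\phi,\psi,\chi$ in a common fibre we therefore have, with uniform errors as $k\to\infty$:
\begin{enumerate}
\item[(a)] $e(\phi,\psi)=-e(\psi,\phi)+o(1)$;
\item[(b)] $e(s\phi,s\psi)=e(\phi,\psi)+o(1)$ if $\phi,\psi\in\cY_s$;
\item[(c)] the sum of $\langle e(\phi,\psi),e(\phi,\chi)\rangle$ over the three cyclic permutations of $(\phi,\psi,\chi)$ is at least $1-o(1)$, unless $\phi=\psi=\chi$.
\end{enumerate}
Here (b) follows from the pointwise formula $s\psi-s\phi=(Ds\circ\phi+o(1))(\psi-\phi)$. For (a) and (c) replace $D\psi$ and $D\chi$ by $D\phi$. The sum in (c) is then $1$ if exactly two of the maps coincide. If they are distinct, it is the sum of the cosines of the angles of a possibly degenerate triangle, which is at least $1$.

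Let $\lambda_\phi$ be the conditional measure of $\nu$ on the fibre of $\pi_k$ through $\phi$, and put
\[
 E_k(\phi)=\int e(\phi,\psi)\,d\lambda_\phi(\psi).
\]
The $\lambda_\phi^s$ are the conditional measures of $\nu_s$. Since $s$ is injective, two elements of $\cY_s$ lie in the same fibre if and only if their images under $s$ do. Hence $s_*\lambda^s_\phi=\lambda^{s^{-1}}_{s\phi}$ for $\nu_s$-almost every $\phi$. By \eqref{eq:reweight} and martingale convergence, $\int\|\lambda_\phi-\lambda_\phi^s\|\,d\nu_s\to0$. Together with (b) this gives
\[
 \sum_s\int\|E_k(s\phi)-E_k(\phi)\|\,d\nu_s(\phi)\to0 .
\]
By (a), $\int E_k\,d\nu\to0$. As $\|E_k\|\le1$, Lemma \ref{lem:poincare}(1) now gives $\int\|E_k\|^2d\nu\to0$. On the other hand, (c) gives
\[
 3\int\|E_k\|^2\,d\nu\ge1-\int\lambda_\phi(\{\phi\})^2\,d\nu(\phi)-o(1).
\]
So the measure of the set $\{\phi:\lambda_\phi(\{\phi\})>\frac12\}$ tends to $1$. On this set $\pi_k$ is injective, and we take a compact subset.
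\end{proof}

Fix this $k$. The formula $d(\phi,\psi)=\max_{i\le k}|\phi(y_i)-\psi(y_i)|$ defines a metric on $\cY'$. By compactness, $d$-close elements are uniformly $C^1$-close. Lemma \ref{lem:prune} gives an $\frac h4$-expander inside $\cY'$. We denote its measures by $\nu'$ and $\nu'_s$. They again satisfy \eqref{eq:limit}.

\subsection{A Local Lie Group}
Choose $r_0<r_1<r_2<1$ with $y_1,\dots,y_k\in B_{r_0}$.

\begin{proposition}\label{prop:closure}
There are compact sets $C\subset\cY'$, of arbitrarily small diameter and with $\nu(C)>0$, which have the following property. If $\phi_i,\psi_i\in C$ and $d(\phi_i,\psi_i)$ is sufficiently small for $i=1,2$, then there are $\chi,\chi'\in C$ with
\[
 \psi_1\phi_1^{-1}\psi_2\phi_2^{-1}\chi=\chi'\qquad\text{on }\overline{B_{r_2}} .
\]
\end{proposition}
\begin{proof}
For small $\eta>0$ and $\phi\in\cY'$ put
\[
 O_\phi=\{\psi\in\cY':\ \psi(y_i)\in\phi(B(y_i,\eta))\text{ for }i\le k\}.
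\]
In terms of $d$-balls in $\cY'$, we have $B_d(\phi,\eta/\Lambda)\subset O_\phi\subset B_d(\phi,\Lambda\eta)$. The space $(\cY',d)$ is a subset of a finite dimensional normed space. So a ball of radius $2\Lambda\eta$ is covered by $c_0$ sets of diameter less than $\eta/(2\Lambda)$, where $c_0$ is independent of $\eta$. This gives
\begin{equation}\label{eq:cover}
 \int_{B_d(\psi,2\Lambda\eta)}\frac{d\nu'(\phi)}{\nu'\big(B_d(\phi,\eta/(2\Lambda))\big)}\le c_0\qquad\text{for all }\psi .
\end{equation}

Now let $\lambda_\phi$ be the normalised restriction of $\nu'$ to $O_\phi$, and $\lambda^s_\phi$ that of $\nu'_s$. By \eqref{eq:cover}, averaging with respect to $\lambda_\phi$ is an operator of norm at most $c_0$ on $L^1(\nu')$. Approximation by continuous functions shows that
\[
 \iint|f(\psi)-f(\phi)|\,d\lambda_\phi(\psi)\,d\nu'(\phi)\to0\qquad(\eta\to0)
\]
for every $f\in L^1(\nu')$. Applying \eqref{eq:reweight} to the density of $\nu'_s$, we get $\int\|\lambda_\phi-\lambda^s_\phi\|\,d\nu'_s\to0$.

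For small $\eta$ and $\psi\in O_\phi$, the map $\phi^{-1}\psi$ is defined on $\overline{B_{r_2}}$. Let $\kappa_\phi$ and $\kappa^s_\phi$ be the images of $\lambda_\phi$ and $\lambda^s_\phi$ under $\psi\mapsto\phi^{-1}\psi$. These are measures on the fixed Polish space $C(\overline{B_{r_2}},\R^q)$. Both the condition $\psi\in O_\phi$ and the map $\phi^{-1}\psi$ are unchanged when $s$ is applied to $\phi$ and $\psi$. Hence $\kappa^s_\phi=\kappa^{s^{-1}}_{s\phi}$ for $\nu'_s$-almost every $\phi$, and so
\[
 \sum_s\int\|\kappa_{s\phi}-\kappa_\phi\|\,d\nu'_s(\phi)\to0 .
\]
Apply Lemma \ref{lem:poincare}(1) to the restrictions of the $\kappa_\phi$ to an increasing sequence of finite partitions which generates the Borel sets. This gives $\iint\|\kappa_\phi-\kappa_\psi\|\,d\nu'd\nu'\to0$. Thus there are measures $\kappa$, depending on $\eta$, with $\int\|\kappa_\phi-\kappa\|\,d\nu'\to0$.

Consider the ball $O=B_d(\phi_*,\eta/(2\Lambda))$, where $\phi_*$ is chosen at random according to $\nu'$. By \eqref{eq:cover}, the ratio $\nu'(B_d(\phi_*,2\Lambda\eta))/\nu'(O)$ has expectation at most $c_0$, and the expectation of the average of $\|\kappa_\phi-\kappa\|$ over $\phi\in O$ tends to $0$. For small $\eta$ we can therefore choose $\phi_*$ and a compact $C\subset O$ such that $\nu'(C)\ge0.9\,\nu'(O)>0$ and, for all $\phi\in C$,
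\[
 O\subset O_\phi,\qquad\nu'(O_\phi)\le2c_0\,\nu'(O),\qquad\|\kappa_\phi-\kappa\|\le\frac1{400c_0}.
\]
By Lusin's theorem we can also arrange that $\nu'(O_\phi)$ is continuous on $C$.

Let $\phi,\psi\in C$ be so close that $\nu'(O_\phi)\ge0.99\,\nu'(O_\psi)$ and that $\|\phi-\psi\|_\infty$ is less than the $d$-distance from $C$ to $\cY'\setminus O$. Let $E\subset C$ be compact, and compare the values of $\kappa_\phi$ and $\kappa_\psi$ on $\psi^{-1}E$. We see that the set of those $\chi\in O_\phi$ for which $\psi\phi^{-1}\chi$ agrees on $\overline{B_{r_2}}$ with an element of $E$ has measure at least $\nu'(E)-0.02\,\nu'(O)$. All these $\chi$ lie in $O$. Those which lie in $C$ form a compact set of measure at least $\nu'(E)-0.12\,\nu'(O)$.

Apply this to $(\phi_1,\psi_1)$ and $E=C$, and then to $(\phi_2,\psi_2)$ and the resulting set. The final set has measure at least $0.66\,\nu'(O)$, and any $\chi$ in it is as required.
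\end{proof}

Choose $C$ of such small diameter that there are open sets $\Omega_0,\Omega_1,\Omega_2$ with
\begin{equation}\label{eq:domains}
 \phi(B_{r_0})\Subset\Omega_0\Subset\phi(B_{r_1})\Subset\Omega_1\Subset\Omega_2\Subset\phi(B_{r_2})
\end{equation}
for all $\phi$ in a $C^1$-neighbourhood of $C$. One can take the images of three concentric balls under a single element of $C$. Let $N$ be the set of the restrictions to $\overline{\Omega_2}$ of the maps $\psi\phi^{-1}$, with $\phi,\psi\in C$. It is compact in the $C^1$ topology. Put $|\tau|=\sup_{y\in\Omega_0}|\tau(y)-y|$. If $\tau=\psi\phi^{-1}$, then $d(\phi,\psi)\le|\tau|$. So an element with $|\tau|$ small is $C^1$-close to the identity, and we simply call it \emph{small}.

\begin{corollary}\label{cor:lie}
Small elements of $N$ are determined by their restrictions to $\Omega_0$, and they form a local group under composition on $\Omega_1$. For some $l$, there is an injective local homomorphism $\theta$ from a neighbourhood of the identity in $N$ to $GL_l(\R)$.
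\end{corollary}
\begin{proof}
Represent elements of $N$ by maps $\psi\phi^{-1}$ on their full domains. By Proposition \ref{prop:closure}, the composition of two small elements agrees on $\overline{\Omega_2}$ with an element $\chi'\chi^{-1}$ of $N$. The inverse of $\psi\phi^{-1}$ is $\phi\psi^{-1}$.

Suppose that small elements $\tau,\tau'$ agree on $\Omega_0$, and write $\tau^{-1}\tau'=\chi'\chi^{-1}$ on $\overline{\Omega_2}$. This map fixes the points $\chi(y_i)\in\Omega_0$. Hence $\pi_k(\chi)=\pi_k(\chi')$, so $\chi=\chi'$ and $\tau=\tau'$. Restriction to $\overline{\Omega_0}$ is therefore a topological embedding of a compact neighbourhood of the identity. Associativity and the continuity of products and inverses can be checked on $\overline{\Omega_0}$, where they are clear. We obtain a locally compact local group.

For small $\tau$, the derivative of $\tau-\mathrm{id}$ has norm at most $\frac12$ on $\Omega_1$. This gives $|\tau^2|\ge\frac32|\tau|$, so the local group has no small subgroups. By \cite[\S8]{Go}, see also \cite[\S4]{DG}, a locally compact local group without small subgroups is locally isomorphic to a Lie group. Ado's theorem now provides $\theta$.
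\end{proof}

\section{Statement and Proof of the Main Theorem}\label{sec:proof}

We can now combine the two parts.

\begin{theorem}\label{thm:main}
Let $G$ be the holonomy groupoid of a $C^2$ foliation, or the groupoid of germs of a countably generated pseudogroup of $C^2$ diffeomorphisms of a manifold. If $G$ is Hausdorff, then
\[
 \mu_A\colon\Ktop_*(G;A)\to K_*(A\rtimes_rG)
\]
is injective for every separable $G$-$C^*$-algebra $A$.
\end{theorem}

As usual, this turns an analytic vanishing theorem into a topological one.

\begin{corollary}
Consider a smooth foliation of a closed manifold $V$, with Hausdorff holonomy groupoid $G$ and with a spin structure on the tangent bundle of the foliation. If there is a leafwise metric of positive scalar curvature, then the class of the leafwise Dirac operator vanishes in $\Ktop_*(G;C(V))$.
\end{corollary}
\begin{proof}
Its image in $K_*(C^*_r(G))$ is the longitudinal index, which is zero by the Lichnerowicz formula on the holonomy covers.
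\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pass to a complete transversal, or to a countable atlas. By Morita invariance we may then assume that $G$ is a Hausdorff groupoid of germs over a countable disjoint union of balls in $\R^q$. For $q=0$ it is equivalent to a discrete space, so let $q\ge1$. By Theorem \ref{thm:free} it suffices to prove that $G$ is expander free.

Suppose that it is not, and use the notation of Section \ref{sec:germs}. Corollary \ref{cor:lie} concerns the limit measure, whereas the contradiction has to be found in the finite sets $X_n$, whose maps $\phi_v$ need not lie in $C$. We will map most of $X_n$, with bounded multiplicity, to a set on which a fixed linear group acts freely.

Let $\cO$ be a small open ball in $C^1(\overline B,\R^q)$ about a point of the support of $\nu|_C$, on which \eqref{eq:domains} holds. For $\phi,\psi\in\cO$ write $\phi\sim\psi$ if $\psi=\tau\phi$ on $B_{r_1}$ for some $\tau\in N$. By \eqref{eq:domains} we then have $|\tau|\le\|\phi-\psi\|_\infty$, so $\tau$ is small and unique. By Corollary \ref{cor:lie}, $\sim$ is an equivalence relation, and $(\psi,\phi)\mapsto\theta(\tau)$ is a cocycle on it. Choosing a base point in each class, we obtain a map
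\[
 \zeta\colon\cO\to GL_l(\R)\times(\cO/{\sim})
\]
with $\zeta(\psi)=\theta(\tau)\zeta(\phi)$ whenever $\psi=\tau\phi$ on $B_{r_1}$. Here $GL_l(\R)$ acts freely, by left multiplication on the first factor. If $\zeta(\phi)=\zeta(\psi)$, then $\phi=\psi$ on $B_{r_1}$.

Consider the set of those $\phi\in\cY$ for which some word $g$ in $S$ is defined on $\phi(\overline B)$ and satisfies $g\phi\in C\cap\cO$. It has positive $\nu$-measure and zero boundary. Since $(\cY,\nu)$ is an expander, it has full measure. Put $\eps=h/100$. There are disjoint compact sets $C_1,\dots,C_J\subset\cY$ of total measure greater than $1-\eps$, and words $g_1,\dots,g_J$, with $g_jC_j\subset C\cap\cO$.

Choose disjoint open neighbourhoods $V_j$ of $C_j$ in $\cY$ such that $g_j$ is defined on $V_j$ and $g_jV_j\subset\cO$. By compactness we can take them so small that, for all $i,j$ and $s\in S$,
\begin{equation}\label{eq:witness}
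 s(V_i\cap\cY_s)\cap V_j\ne\emptyset\quad\Longrightarrow\quad s(C_i\cap\cY_s)\cap C_j\ne\emptyset .
\end{equation}
If the right hand side holds, then $g_jsg_i^{-1}$ carries one element of $C\cap\cO$ to another. It therefore restricts to a small element of $N$. Let $\Delta\subset GL_l(\R)$ be the group generated by the finitely many matrices $\theta(g_jsg_i^{-1})$ which arise in this way. It does not depend on $n$.

Call $v\in X_n$ \emph{good} if $\phi_v\in V_j$ for some $j$, and then put $z_v=\zeta(g_j\phi_v)$. For large $n$ the good points have mass greater than $1-\eps$. By Proposition \ref{prop:extend}(2), the map $v\mapsto z_v$ is at most $J$-to-one. If an edge with label $s$ leads from a good point $v$ to a good point $w$, then \eqref{eq:witness} gives
\[
 z_w=\theta(g_jsg_i^{-1})\,z_v
\]
for the corresponding indices $i,j$.

By \cite{GHW}, every countable linear group is exact, that is, it has property A. Applying this on each $\Delta$-orbit, we get a finite set $R\subset\Delta$ and probability measures $\xi_z$ supported in $Rz$, such that $\|\xi_z-\xi_{az}\|\le\eps$ for each of our generators $a$. Put $f(v)=\xi_{z_v}$ for good $v$, and $f(v)=0$ otherwise. Lemma \ref{lem:poincare}(1) gives
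\[
 \iint\|f(v)-f(w)\|\,dm(v)\,dm(w)\le3\eps/h=0.03 .
\]
Hence there is a good $v$ such that $\|f(v)-f(w)\|<1$ for all $w$ in a set of mass at least $\frac12$. Each such $w$ is good and satisfies $z_w\in R^{-1}Rz_v$. There are at most $J|R|^2$ of them. So for all large $n$ the expander $X_n$ has a point of mass at least $1/(2J|R|^2)$. This contradicts the choice of the $X_n$.
\end{proof}

\begin{remark}
In Section \ref{sec:germs}, property (H) enters only in Step 3 of Proposition \ref{prop:extend}. There it guarantees that the relations given by the cycles of the expander persist when the base point moves. The fact that arrows are determined by their germs enters only through Proposition \ref{prop:extend}(2). Neither assumption can be omitted from Theorem \ref{thm:main}. For the first this follows from \cite{HLS}. For the second, let the group of \cite{OA} act trivially on a point. In particular, the theorem concerns holonomy groupoids and not monodromy groupoids.
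\end{remark}

\end{document}
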